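# The longest self-avoiding path in critical planar percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L(n)$ be the length of the longest self-avoiding open path in the box $[-n,n]^2$, for critical site percolation on the triangular lattice. We prove that $\mathbb E[L(n)]=n^{d_{\max}}\psi(n)$ for an exponent $d_{\max}$ and a slowly varying function $\psi$, and that $L(n)/\mathbb E[L(n)]$ converges in distribution. The limit is positive, non-deterministic, and a measurable function of the scaling limit of the configuration. The longest crossing of the box has the same order of magnitude, so the maximal path exponent of the physics literature exists.

## 1 Introduction

Critical percolation clusters in the plane are fractal, and each natural kind of path inside them is expected to have its own length exponent. For cluster boundaries and lowest crossings the exponents are known, because belonging to such a path is an arm event. Paths defined by an optimization have no such description, and for the shortest path the existence of the exponent was proved only recently [DMMY]. This paper settles two questions about the longest path.

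- Does the length of the longest self-avoiding open path in a box grow like a power of the side length?
- Does this length have a scaling limit?

### 1.1 Scaling limit for the length of the longest open path

Each site of the triangular lattice, with edges of length $1$, is open or closed with probability $1/2$, independently. Paths and circuits are always self-avoiding. Write $\Lambda_R=[-R,R]^2$. Let $L(R)$ be the maximal number of edges of an open path in $\Lambda_R$, and set $\lambda(R)=\mathbb E[L(R)]$.

A **quad** is a closed polygonal Jordan domain with two disjoint marked boundary arcs, all vertices and arc endpoints being rational. It is **crossed** if the hexagons centered at open sites cover a connected compact subset of it that meets both arcs. Let $\chi_R$ record, for every quad $Q$, whether $RQ$ is crossed. As $R\to\infty$, $\chi_R$ converges in distribution, in the product topology, to a limit $\chi$ which is a function of $\mathrm{CLE}_6$; see [S, CN, SS] and [GPS, Section 2.3].

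**Theorem 1.1 (Exponent and scaling limit of the longest path).**

1. There are an exponent $d_{\max}$ and a slowly varying function $\psi$ such that $\lambda(R)=R^{d_{\max}}\psi(R)$.
2. We have
$$\Big(\chi_n,\ \frac{L(n)}{\lambda(n)}\Big)\xrightarrow[n\to\infty]{\mathrm d}(\chi,X),$$
and all moments of $L(n)/\lambda(n)$ converge to those of $X$. The variable $X$ is a measurable function of $\chi$, is almost surely positive, and has unbounded support.

In physics the exponent is usually defined through paths between two terminals. This gives the same value.

**Corollary 1.2 (The longest crossing).** Let $L^\times(n)$ be the length of the longest open left-right crossing of $\Lambda_n$. Conditionally on the existence of a crossing, $L^\times(n)/\lambda(n)$ is tight in $(0,\infty)$. In particular, $L^\times(n)=n^{d_{\max}+o(1)}$ in probability under this conditioning.

**Earlier work.** The maximal path exponent is one of the standard geometric exponents of percolation, with a numerical value near $1.4$ in the plane [SA]. It describes a limiting case of nonlinear resistor networks, and has been studied by real-space renormalization [HA] and by field theory [JS]. These works assume that it exists.

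The lowest crossing [MZ] and the backbone [NQSZ] give rigorous power bounds, which translate into $4/3\le d_{\max}\le 1.6434$. For bond percolation on $\mathbb Z^2$, Damron, Hanson and Sosoe [DHS, Remark 6] note that their method makes the longest crossing longer than the lowest one by a power of $\log n$.

The closest theorems concern other quantities. Garban, Pete and Schramm [GPS] proved the convergence of the counting measures on clusters, interfaces and pivotal sites. Đanković, Markering, Miller and Yuan [DMMY] proved the convergence of the chemical distance and of random walk. We do not use the latter results. One difference with shortest paths is that two long paths cannot be concatenated: if they meet, erasing the loop may destroy most of their length.

### 1.2 Questions left open

We do not compute $d_{\max}$ or the law of $X$. We expect that $\psi$ converges to a constant and that $d_{\max}$ is the largest dimension of a simple curve in the $\mathrm{CLE}_6$ gasket, but we prove neither statement.

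## 2 Proof strategy

We compare the true length of a path with its coarse length $\ell_r$, which counts steps of size about $r$.

**Inserting pockets.** A pocket is a region enclosed by a circuit with only two open sites. A path through a pocket can be optimized there without affecting anything else. In Section 5 we show that every open path can be diverted, at a controlled cost, through a positive density of pockets of a prescribed kind. This is in the spirit of Kesten's pattern theorem [K] and of enhancement arguments [AG].

**Estimates up to constants.** Sections 4 and 6 show that the largest $\ell_r$-length available near a path is comparable to the number of $s$-boxes it meets, times the typical optimum in one box. The lower bound is first proved at certain good scales, where a growth inequality holds, and then extended to all scales. A similar passage through good scales appears in [ABBDS].

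**Removing the constants.** In Section 7 we take the best constants with which true length can be converted into coarse length and back. If they are not inverse to each other, then pockets holding an exceptionally long path improve one of them. The scheme of improving optimal comparison constants is due to Gwynne and Miller [GM].

**Passing to the limit.** In Section 8 we show that, for fixed $k$, the largest $\ell_{R/k}$-length is asymptotically determined by $\chi_R$. For this we pull apart the strands of a path that nearly touch. Section 9 combines these results.

## 3 Notation and preliminary results

### 3.1 Basic notation and standard tools

We identify paths with polygonal curves. We write $B(x,a)$ for a closed disc and $A(x;a,b)$ for an annulus. An **arm** is a path crossing an annulus. All scales are large, and we ignore the rounding of radii to the lattice. The letters $c,C$ denote absolute positive constants that may change from line to line.

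A **block** of a graph is a maximal 2-connected subgraph or a bridge. An **ear** of a subgraph is a path meeting it exactly at its two distinct ends. Adding an ear preserves 2-connectivity. By Menger's theorem, a 2-connected graph has the following properties:

- an edge and a vertex lie on a common circuit;
- two distinct vertices are joined by a path through any given third vertex;
- two distinct vertices are joined to any given circuit by two disjoint paths.

Besides the convergence of $\chi_R$, we use the following facts [N, SW].

**(P1)** The RSW estimates and the FKG and BK inequalities hold. In particular, $A(x;a,b)$ has an open arm with probability at most $C(a/b)^c$. For fixed $\rho$, the maximal number of disjoint open paths of diameter at least $\rho R$ in $\Lambda_R$ has exponential tails, uniformly in $R$.

**(P2)** In $A(x;a,b)$, four arms of alternating colors have probability at most $C(a/b)^{1+c}$. Five disjoint monochromatic arms, not all of the same color, have probability at most $C(a/b)^2$. For six such arms the bound is $C(a/b)^{2+c}$.

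**(P3)** The maximal number of disjoint open arms in an annulus equals the minimal number of open sites on a circuit in the annulus around its hole.

### 3.2 Walls, thick circuits and junctions

The first lemma is a version of the classical use of six arms to exclude near double points [ADA].

**Lemma 3.1 (No double passage near an almost closed path).** Fix $M,K,\rho,\eta>0$. If $\delta$ is small enough and $R$ is large, the following holds with probability at least $1-\eta$. There is no $x\in\Lambda_{MR}$ such that $A(x;2\delta R,\rho R)$ has four disjoint open arms, and also two disjoint arms whose open sites are covered by $K$ discs of radius $\delta R$.

*Proof.* By (P2) and a union bound, we can choose $\rho=\rho_0>\dots>\rho_{2K+1}$, with $\rho_{i+1}\le\rho_i/10$, so that with probability at least $1-\eta$ no annulus $A(x;\rho_{i+1}R,\rho_iR)$ with $x\in\Lambda_{MR}$ has four open and two closed disjoint arms. Let $2\delta\le\rho_{2K+1}$. Each disc meets at most two of these $2K+1$ annuli, so in one of them the two additional arms are closed. ∎

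**Lemma 3.2 (Walls).** For each $\eta>0$ there are $K,\delta>0$ such that, for large $R$, with probability at least $1-\eta$ the annulus $A(x;R,2R)$ contains a circuit around $x$ with at most $K$ open sites, at mutual distances greater than $\delta R$.

We call such a circuit a **wall**.

*Proof.* Choose $K$ so that, with probability at least $1-\eta/2$, the annulus $A(x;1.4R,1.6R)$ has at most $K$ disjoint open arms. Take $K+2$ evenly spaced nested annuli between this one and $A(x;R,2R)$. Two consecutive ones have the same maximal number $k$ of disjoint open arms.

By (P3), the smaller annulus contains a circuit with $k$ open sites. These lie on $k$ disjoint open arms of the larger one. If two of them were within distance $\delta R$, we would see four open arms, and two arms along the circuit. Lemma 3.1 excludes this for small $\delta$. ∎

**Lemma 3.3 (Thick circuits).** Fix $M,\rho,\eta>0$. There is $\varepsilon>0$ such that, for large $R$, the following hold in $\Lambda_{MR}$ with probability at least $1-\eta$.

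1. Every open path from a site $x$ to the outside of $B(x,\rho R)$ uses, before leaving $B(x,\rho R/2)$, an edge of an open circuit in $B(x,\rho R)$ of diameter at least $\varepsilon R$.
2. Every open circuit of diameter at least $\rho R$ surrounds a disc of radius $\varepsilon R$.

*Proof.* For item 1, stop the path at the boundary of $B(x,\rho R)$. It runs through a chain of blocks of the open subgraph of this disc. Consecutive blocks meet at a cut vertex that separates the two ends of the path.

If item 1 fails, the blocks used before leaving $B(x,\rho R/2)$ have diameter at most $2\varepsilon R$. Then at least $c\rho/\varepsilon$ squares of a grid of mesh $\varepsilon R$ contain such a cut vertex in $A(x;\rho R/4,\rho R/2)$. Each of these vertices has four alternating arms to distance $\rho R/5$. By (P2), the expected number of squares containing a site with such arms is $O(\varepsilon^{-1+c})$. Markov's inequality gives item 1.

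For item 2, let $p,q$ be sites of the circuit with $|p-q|\ge\rho R$, and let $\sigma_1,\sigma_2$ be its two arcs between them. Apply Lemma 3.2 around each point of a grid of mesh $\rho R/100$. With probability at least $1-\eta/4$, every such pair $p,q$ is then separated by a wall at distance at least $\rho R/4$ from both.

Some arc of this wall joins $\sigma_1$ to $\sigma_2$ inside the circuit. Take a point $w$ of this arc equidistant from $\sigma_1$ and $\sigma_2$. If the common distance is at most $\varepsilon R$, then $\sigma_1,\sigma_2$ give four open arms around $w$ and the wall gives two more arms. For small $\varepsilon$ this is excluded by Lemma 3.1. Hence the circuit surrounds $B(w,\varepsilon R)$. ∎

An open site $z$ is an **$a$-junction** if there are five disjoint arms from its neighbors to $\partial B(z,a)$ which are, in cyclic order, open, open, closed, open, closed. By (P2), this has probability at most $Ca^{-2}$.

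**Lemma 3.4 (Every long path contains a junction).** For each $\eta>0$ there is $\rho\in(0,1/2)$ such that, for large $R$, with probability at least $1-\eta$ every open arm of $A(0;R,4R)$ contains a $\rho R$-junction.

*Proof.* Take a wall in $A(0;1.5R,3R)$. The arm passes from its inside to its outside at some site $z_0$. For a small fixed $\delta$, the disc $B=B(z_0,\delta R)$ contains no other open site of the wall.

By Lemma 3.3, after $z_0$ and before leaving $B(z_0,\delta R/2)$, the arm uses an edge of a block $\mathfrak B$ of the open subgraph of $B$ with diameter at least $\varepsilon R$. We may take $\varepsilon\le\delta$. Let $z$ be the first site of the arm in $\mathfrak B$, counting from $z_0$.

The block gives two disjoint open arms from $z$ to distance $\varepsilon R/5$. The original arm, followed backwards from $z$, gives a third. The third is not connected to $\mathfrak B\setminus\{z\}$ by an open path in $B\setminus\{z\}$. Indeed, if $z=z_0$ the wall separates them. If $z\ne z_0$, a connection would put the predecessor of $z$ on an ear of $\mathfrak B$, hence in $\mathfrak B$. So there is a closed arm on each side of the third arm, and $z$ is an $\varepsilon R/5$-junction. ∎

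## 4 Coarse lengths and an upper bound via lattice animals

Let $\phi(u)=\min(1,(u-1)_+)$. For $r\ge1/2$ and a path $\gamma=(v_0,\dots,v_m)$, define
$$\ell_r(\gamma)=\max_{i_0\le\dots\le i_p}\ \sum_{j=1}^p\phi\big(|v_{i_j}-v_{i_{j-1}}|/r\big).$$
Thus $\ell_{1/2}$ is the number of edges. If $\gamma$ is split into $\gamma_1$ and $\gamma_2$, at a site or by deleting an edge, then
$$\ell_r(\gamma_1)+\ell_r(\gamma_2)\le\ell_r(\gamma)\le\ell_r(\gamma_1)+\ell_r(\gamma_2)+1.\tag{4.1}$$

Let $L_r(R)$ be the maximum of $\ell_r$ over open paths in $\Lambda_R$, and let $\lambda_r(R)=\mathbb E[L_r(R)]$. We only use scales $R\ge C_0r$, where $C_0$ is a large absolute constant, so that $\lambda_r(R)\ge1$. *No constant below depends on $r$.*

An **$s$-cell** is a square of the grid of mesh $s/4$. For a cell $Q$, let $Q^+$ be the translate of $\Lambda_s$ by the site nearest to the center of $Q$. We cut a path into consecutive disjoint **$s$-pieces**, stopping each piece as soon as its diameter reaches $s/4$. A piece starting in $Q$ lies in $Q^+$.

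Let $W_Q$ be the maximum of $\sum_\pi(\ell_r(\pi)+1)$ over families of disjoint open paths $\pi$ in $Q^+$, all but at most one of diameter at least $s/4$.

**Lemma 4.1 (Tails and doubling).** The variables $W_Q/\lambda_r(s)$ and $L_r(s)/\lambda_r(s)$ have uniformly exponential tails. Moreover,
$$\mathbb P\big(L_r(s)\ge\lambda_r(s)/2\big)\ge c\qquad\text{and}\qquad\lambda_r(2s)\le C\lambda_r(s).$$

*Proof.* Write $\mu=\lambda_r(s)$. By (4.1), a path with $\ell_r\ge j(2\mu+2)$ has $j$ disjoint subpaths with $\ell_r\ge2\mu$. So if $W_Q\ge Cj\mu$, then $Q^+$ contains $j$ disjoint open paths with $\ell_r\ge2\mu$, or $j$ disjoint open paths of diameter at least $s/4$. The first event has probability at most $2^{-j}$, by the Markov and BK inequalities. The second is controlled by (P1).

Since $W_Q$ dominates a copy of $L_r(s)$, both tail bounds follow. The lower bound is then the Paley–Zygmund inequality. Finally, by (4.1), $L_r(2s)$ is at most a sum of boundedly many $W_Q$. ∎

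A **system** is a finite family of disjoint open paths, and its length is the sum of their lengths. A **modification within distance $a$** is a system with the same pairs of endpoints, contained in the $a$-neighborhood of the original. Let $n_s(\gamma)$ be the number of $s$-cells met by $\gamma$.

Given $s\le R$, the symbol $\Xi$ denotes a nonnegative random variable, which may change from line to line, such that
$$\mathbb E[\Xi]\le C\log(2R/s).$$

**Lemma 4.2 (Upper bound).** Every system $\gamma$ of $N$ paths in $\Lambda_R$ satisfies
$$\ell_r(\gamma)\le C\lambda_r(s)\big(n_s(\gamma)+N\Xi\big).$$

*Proof.* This is a greedy lattice animal estimate, as in [CGGK]. The $W_Q$ have a finite range of dependence. By Lemma 4.1 and Hölder's inequality, every set $\mathbb A$ of $n$ cells satisfies
$$\mathbb E\Big[\exp\Big(c\sum_{Q\in\mathbb A}W_Q/\lambda_r(s)\Big)\Big]\le C^n.$$
At most $(R/s)^2C^n$ such sets are connected and meet $\Lambda_R$. For a large constant $C'$, let $\Xi$ be the maximum of $\big(\sum_{Q\in\mathbb A}W_Q/\lambda_r(s)-C'|\mathbb A|\big)_+$ over these connected sets. Then $\mathbb E[e^{c\Xi}]\le C(R/s)^2$, and Jensen's inequality bounds $\mathbb E[\Xi]$.

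Now cut the paths of $\gamma$ into $s$-pieces and use (4.1). The cells met by $\gamma$ form at most $N$ connected sets, and each of the $N$ final pieces contributes at most one more $W_Q$. ∎

## 5 Inserting pockets along arbitrary paths

### 5.1 Pockets and patterns

Let $x$ be a site. A **pocket** at $(x,t)$ is a circuit around $x$ in $A(x;4t,5t)$ with exactly two open sites, called its **terminals**. If there are several such circuits, we choose one by a fixed translation-invariant rule. The **core** is $B(x,3t)$. The **value** $V_r(x,t)$ is the largest $\ell_r$-length of an open path joining the terminals inside the circuit. It is $0$ if there is no pocket or no such path.

Suppose a system meets the core and has no endpoint in $B(x,5t)$. Then its part inside the pocket is a single path between the terminals, and this path can be replaced by any other. We say that the system **runs through** the pocket.

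Let $Y_r(x,t)$ be the largest $\ell_r$-length of an open path in $B(x,t)$ that extends to an open path in $B(x,3t)$ with both ends on $\partial B(x,3t)$. It is $0$ if there is none. Let $\mathsf{Thru}(x,t)$ be the increasing event that an open path with both ends outside $B(x,30t)$ meets $B(x,3t)$.

**Lemma 5.1 (Sealing a long path in a pocket).** There is an absolute constant $c_1>0$ such that, for every $y>0$, the event $H=\{Y_r(0,t)\ge y\}$ satisfies
$$\mathbb P\big(H\cap\{V_r(0,t)\ge y\}\cap\mathsf{Thru}(0,t)\big)\ge c_1\mathbb P(H).$$

*Proof.* All annuli here are centered at $0$. Let $n(A)$ be the maximal number of disjoint open arms in $A$. Take evenly spaced annuli $A(4.4t,4.6t)=A_0\subset\dots\subset A_m=A(4t,5t)$. By BK and RSW,
$$\mathbb P(n(A_i)=2)\ge\mathbb P(n(A_i)\ge2)\,\mathbb P(n(A_i)=0)\ge c.$$
Also $\sum_i\mathbb P(n(A_i)\ne n(A_{i+1}))\le\mathbb E[n(A_0)]\le C$. So, for a large absolute $m$, some $i$ satisfies $\mathbb P(n(A_i)=n(A_{i+1})=2)\ge c/2$.

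Write $A_i=A(a,b)$ and $A_{i+1}=A(a',b')$. Let $G$ be the event that:

- each of $A(2t,3t)$, $A(a',a)$ and $A(b,b')$ contains two disjoint open circuits around $0$;
- each of $A(2t,a)$ and $A(b,31t)$ has two disjoint open arms.

The events $H$ and $G$ are increasing and independent of $A_i$. The FKG inequality, applied conditionally on $A_i$, gives
$$\mathbb P\big(H\cap G\cap\{n(A_{i+1})\ge2\}\cap\{n(A_i)\le2\}\big)\ge c_1\mathbb P(H).$$

On this event, let $\pi$ realize $Y_r(0,t)$. Delete the inner sites of $\pi$ and any one further site. One of the two extensions of $\pi$ survives, and so does one member of each pair of circuits or arms above. Hence an end of $\pi$ is still connected to $\partial B(0,31t)$. By Menger's theorem, $\pi$ extends to an open path with both ends on $\partial B(0,31t)$. By (P3) there is a pocket, and this path runs through it. ∎

**Definition 5.2 (Patterns).** A **$q$-pattern at scale $t$** is an event $E$ with the following properties. It is determined by $B(0,5t)$ and implies that there is a pocket at $(0,t)$. Moreover, there is an event $H\supset E$, determined by the core, such that
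$$\mathbb P(H)\ge q\qquad\text{and}\qquad\mathbb P\big(E\cap\mathsf{Thru}(0,t)\big)\ge\tfrac12c_1\mathbb P(H).$$

A pattern need not be monotone.

### 5.2 The insertion proposition

It is essential in Section 7 that the constant $K_*$ below does not depend on $q$.

**Proposition 5.3 (Insertion).** For each $\eta>0$ there is $K_*=K_*(\eta)$, and for each $q>0$ there is $J=J(\eta,q)$, with the following property. Let $s_1,\dots,s_J,R$ be scales with $s_{j+1}\ge K_*s_j$ and $R\ge K_*s_J$. For each $j$, let $E_j$ be a $q$-pattern at a scale $t_j\in[C_0r,s_j/K_*]$.

Then the following holds on an event of probability at least $1-\eta$, determined by $B(0,5R)$. Let $\gamma$ be any system that meets $B(0,R)$ and has no endpoint in $B(0,5R)$. There is $j$ such that, after replacing at most one subpath, $\gamma$ runs through a pocket at which a translate of $E_j$ occurs. The removed subpath has $\ell_r$-length at most $K_*\lambda_r(s_j)$. The pocket and both subpaths lie in $B(0,5R)$.

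*Proof.* Take $\rho$ from Lemma 3.4, with failure probability $\eta/3$. We will choose constants $K_1$, $\varepsilon$ and $K_2$, in this order and depending only on $\eta$. Then $K_*$ is taken large in terms of all of them.

*Step 1: Circuits whose interiors can be resampled.* Fix $j$ and a point $o$, and write $s=s_j$, $t=t_j$, $E=E_j$. Let $H$ be the event attached to $E$.

Consider the outer boundary circuits of the blocks of the open subgraph of $A(o;s,4s)$. Keep those that surround a disc of radius $\varepsilon s$ but do not surround $o$. Two of them share at most one site, so they are nested or have disjoint interiors. Let $\mathcal C$ be the set of outermost ones. Then $\#\mathcal C\le m_0:=16\varepsilon^{-2}$.

Let $\mathcal G$ be the $\sigma$-field generated by $\mathcal C$ and by the states of the sites of $B(o,K_1s)$ that are not strictly inside a member of $\mathcal C$. Changing the sites inside $\Gamma\in\mathcal C$ affects neither $\Gamma$ nor the block boundaries outside it, so it does not change $\mathcal C$. Hence, given $\mathcal G$, the sites inside these circuits are independent and fair.

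*Step 2: Attaching a pocket to a circuit.* Let $\Gamma\in\mathcal C$. Since $1000t\le\varepsilon s$, we can slide a disc of radius $1000t$ inside $\Gamma$ until it touches $\Gamma$ at a point $y$. Let $x_\Gamma$ be the site nearest to the point of the radius through $y$ at distance $100t$ from $y$. These choices depend only on $\Gamma$.

Let $I_\Gamma$ be the event that $E$ occurs at $x_\Gamma$ and some site of the core belongs to the block of $\Gamma$. We claim that
$$\mathbb P(I_\Gamma\mid\mathcal G)\ge c_2\mathbb P(H)\tag{5.1}$$
for an absolute $c_2\in(0,1)$.

Complete the configuration inside $\Gamma$ by independent fair sites elsewhere. In this configuration ask for $E\cap\mathsf{Thru}$ at $x_\Gamma$, for an open circuit $\sigma$ around $A(x_\Gamma;20t,30t)$, and for an open circuit $\sigma'$ around $A(y;110t,112t)$. Both annuli avoid $B(x_\Gamma,5t)$. By FKG conditionally on this disc, the probability of all three is at least $c_2\mathbb P(H)$.

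The circuit $\Gamma$ passes through $y$ and leaves $B(y,112t)$, so it meets $\sigma'$ at two sites at least. Also, $\sigma'$ enters the interior of $\sigma$. Therefore an arc of $\sigma'$ inside $\Gamma$ is an ear of $\Gamma$ meeting $\sigma$ twice, and $\sigma$ lies in the block of $\Gamma$. Finally, $\mathsf{Thru}$ provides an ear of $\sigma$ through the core. This proves (5.1).

*Step 3: Regular and successful annuli.* Let $p_*=c_2^{m_0}/2$. Call $(o,j)$ **regular** if:

- (a) $A(o;5s,K_1s)$ does not have four open and two closed disjoint arms;
- (b) if $A(o;s,4s)$ has a closed arm, then each of its open arms meets some $\Gamma\in\mathcal C$ at two sites;
- (c) given $\mathcal G$, the probability that $B(o,K_1s)$ contains an open path with $\ell_r>K_2\lambda_r(s)$ is at most $p_*$.

Regularity is $\mathcal G$-measurable, because closed arms, and open arms violating (b), never enter the interior of a member of $\mathcal C$.

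Condition (a) fails with probability at most $CK_1^{-2-c}$. For (b), apply Lemma 3.3. When $\varepsilon$ is small, with probability close to one each open arm has an edge in a block whose outer boundary surrounds a disc of radius $\varepsilon s$. If there is a closed arm, this boundary does not surround $o$. The edge then lies on or inside some $\Gamma\in\mathcal C$, so the arm meets $\Gamma$ twice. Condition (c) holds with probability close to one when $K_2$ is large, by Lemma 4.1 and Markov's inequality. So, given $K_1$, we can choose $\varepsilon$ and then $K_2$ so that
$$\mathbb P\big((o,j)\text{ is not regular}\big)\le CK_1^{-2-c}.\tag{5.2}$$

Call $(o,j)$ **successful** if it is regular, all the events $I_\Gamma$ occur, and every open path in $B(o,K_1s)$ that avoids the cores at the sites $x_\Gamma$ has $\ell_r\le K_2\lambda_r(s)$. Given $\mathcal G$, the last condition is independent of the cores, while $I_\Gamma$ implies that $H$ occurs in the core at $x_\Gamma$. With $m=\#\mathcal C$, we get on the regular event
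$$\mathbb P(\text{success}\mid\mathcal G)\ge\big(c_2\mathbb P(H)\big)^m-p_*\mathbb P(H)^m\ge p_*q^{m_0}.\tag{5.3}$$

*Step 4: Every junction has a successful annulus.* For a site $z\in B(0,4R)$, let $o_j(z)$ be the nearest point of $(s_j/10)\mathbb Z^2$. Call $j$ **spoiled** if $(o_j(z),j)$ is not regular for some $\rho R$-junction $z\in B(0,4R)$.

A junction with $o_j(z)=o$ gives five arms in $A(o;K_1s_j,\rho R/2)$, and this event is independent of the regularity of $(o,j)$. By (P2) and (5.2),
$$\mathbb P(j\text{ is spoiled})\le C\Big(\frac R{s_j}\Big)^2\Big(\frac{K_1s_j}{\rho R}\Big)^2K_1^{-2-c}=C\rho^{-2}K_1^{-c}.$$
We choose $K_1$ so that this is at most $\eta/6$. Then, with probability at least $1-\eta/3$, at most $J/2$ indices are spoiled.

Now fix $z$. Each disc $B(o_j(z),K_1s_j)$ lies in the hole of the annulus of index $j+1$. Reveal the $J$ families $\mathcal C$ around $z$, and all sites that are not strictly inside their circuits.

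This already determines whether $z$ is a $\rho R$-junction. Indeed, the closed arms avoid the hidden sites. An open arm can be rerouted along the circuits, within its sector, while continuing to avoid any one given site. By Menger's theorem, the existence of one open arm, or of two disjoint ones, in a sector does not depend on the hidden sites.

Next reveal the hidden sites for $j=1,\dots,J$ in turn. Regularity of $(o_j(z),j)$ is known just before step $j$, and success is known just after it. By (5.3), the expected number of junctions with at least $J/2$ regular indices and no successful one is at most
$$C\rho^{-2}(1-p_*q^{m_0})^{J/2}.$$
We choose $J$ so that this is at most $\eta/3$.

*Step 5: Rerouting.* On the three likely events above, $\gamma$ contains a junction $z$ for which some $(o,j)$, with $o=o_j(z)$, is successful. The junction supplies two closed arms. By (a), the annulus $A(o;5s_j,K_1s_j)$ therefore has at most three disjoint open arms. So only one path of $\gamma$ meets $B(o,5s_j)$, and it stays in $B(o,K_1s_j)$ between its first and last visits.

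If this path meets one of the cores, no replacement is needed. Otherwise, by (b), it meets some $\Gamma\in\mathcal C$ twice. Let $u\ne v$ be its first and last sites in the block of $\Gamma$. The subpath from $u$ to $v$ avoids the cores, so its $\ell_r$-length is at most $K_2\lambda_r(s_j)$. We replace it by a path in the block from $u$ to $v$ through a site of the core at $x_\Gamma$. ∎

**Corollary 5.4 (A positive density of pockets).** There is an absolute $\eta_*>0$ with the following property. Take patterns and scales as in Proposition 5.3 with $\eta=\eta_*$, and let $R\ge s\ge K_*s_J$. Every system $\gamma$ of $N$ paths in $\Lambda_R$ can be made to run through at least $c\,n_s(\gamma)-N\Xi$ pockets with these patterns. Each pocket requires at most one replacement as in Proposition 5.3. The replacements take place in disjoint discs of radius $5s$ that meet $\gamma$ and contain no endpoint.

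*Proof.* Call an $s$-cell bad if the event of Proposition 5.3, with $s$ in place of $R$, fails around the site nearest to its center. These events have a finite range of dependence. For small $\eta_*$, the argument of Lemma 4.2 shows that every connected set of $n$ cells meeting $\Lambda_R$ contains at most $n/2+\Xi$ bad cells.

From the cells met by $\gamma$, discard the bad ones and the at most $CN$ cells near an endpoint. A fixed fraction of the remaining cells have disjoint discs of radius $5s$. Apply the proposition in each of these discs. ∎

## 6 Good scales and the matching lower bound

For a small absolute constant $\theta>0$, call a scale $t\ge C_0r$ **good** if
$$\mathbb P\big(Y_r(0,t)\ge\theta\lambda_r(t)\big)\ge\theta.$$

**Lemma 6.1 (Good scales have bounded gaps).** If $\theta$ is small enough, every interval $[t,Ct]$ with $t\ge C_0r$ contains a good scale.

*Proof.* The scale $C_0r$ is good for small $\theta$, since $\lambda_r(C_0r)\le C$ by (P1), while $\mathbb P(Y_r(0,C_0r)\ge1)\ge c$ by RSW.

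*Step 1: Growth implies goodness.* Let $g$ be a large absolute constant, and suppose that $\lambda_r(gt)\ge\sqrt g\,\lambda_r(t)$. By Lemma 4.1 and (P1), with probability at least $c$ the following all hold:

- some open path in $\Lambda_{gt}$ has $\ell_r\ge\lambda_r(gt)/2$;
- this path has at most $g^3$ $t$-pieces;
- $W_Q\le C(\log g)\lambda_r(t)$ for all $t$-cells $Q$ meeting $\Lambda_{gt}$.

The pieces starting within distance $10t$ of an endpoint contribute at most $C(\log g)\lambda_r(t)\le\lambda_r(gt)/4$. Every other piece has $\ell_r\ge1$, so by (4.1) one of them has $\ell_r\ge\lambda_r(t)/(8g^3)$. This piece is a candidate for $Y_r(x,t)$, where $x$ is the site nearest to the center of its starting cell. A union bound over the $O(g^2)$ cells shows that $t$ is good if $\theta$ is small in terms of $g$.

*Step 2: Goodness implies growth.* Let $t$ be good. By Lemma 5.1, the event that $Y_r(0,t)$ and $V_r(0,t)$ are both at least $\theta\lambda_r(t)$ is a $\theta$-pattern. Apply Corollary 5.4 with this pattern for every $j$ and with $s_j=K_*^jt$, and then optimize inside each pocket. For $Ct\le s\le R$, every system $\gamma$ of $N$ paths in $\Lambda_R$ gets a modification $\tilde\gamma$ within distance $10s$ such that
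$$\ell_r(\tilde\gamma)\ge\theta\lambda_r(t)\big(c\,n_s(\gamma)-N\Xi\big).\tag{6.1}$$

With probability at least $c$, some open path in $\Lambda_R$ has $n_s\ge R/s$. Taking $s=Ct$ and using Lemma 4.1, we obtain $\lambda_r(R)\ge c(R/t)\lambda_r(t)$ for all $R\ge t$. Since $\lambda_r(gt)\le C\lambda_r(t)$, the inequality $\lambda_r(g^{i+1}t)<\sqrt g\,\lambda_r(g^it)$ must fail for some $1\le i\le C$. By Step 1, this scale $g^it$ is good. The lemma follows by induction. ∎

Let $\nu(R,s)$ be the expectation of the maximum of $n_s$ over open paths in $\Lambda_R$. It does not depend on $r$.

**Proposition 6.2 (Estimates up to constants).** Let $Cr\le s\le R$. Every system $\gamma$ of $N$ paths in $\Lambda_R$ has a modification $\tilde\gamma$ within distance $10s$ such that
$$\ell_r(\tilde\gamma)\ge\lambda_r(s)\big(c\,n_s(\gamma)-N\Xi\big).\tag{6.2}$$
Moreover,
$$c\,\nu(R,s)\le\frac{\lambda_r(R)}{\lambda_r(s)}\le C\nu(R,s),\qquad c\,\frac Rs\le\nu(R,s)\le C\Big(\frac Rs\Big)^{2-c}.\tag{6.3}$$

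*Proof.* For (6.2), apply (6.1) with a good scale $t$ comparable to $s$.

The lower bound on $\nu$ is RSW. A path of diameter at most $\sqrt{Rs}$ meets at most $CR/s$ cells. Every cell met by a larger path has an open arm to distance $\sqrt{Rs}/3$. So (P1) gives the upper bound on $\nu$.

For the first pair of inequalities, take expectations in (6.2) and in Lemma 4.2, and use doubling. The error $\mathbb E[\Xi]$ is negligible when $R/s$ is large, and doubling alone covers bounded $R/s$. ∎

**Lemma 6.3 (Exceptionally long paths).** For each $T>0$ there is $q>0$ such that $\mathbb P(Y_r(0,t)\ge T\lambda_r(t))\ge q$ whenever $t/r$ is large enough.

*Proof.* Let $k_0$ be large, and take a good scale $u$ with $k=t/u\in[k_0,Ck_0]$. When $t/r$ is large, $\theta\lambda_r(u)\ge4$. Place sites $x_1,\dots,x_m$, with $m\ge ck^2$, in a square array of spacing $100u$ inside $B(0,t/2)$. List them row by row, in alternating directions.

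By FKG and RSW, the following hold with probability bounded below in terms of $k_0$:

- For each $i$, $Y_r(x_i,u)\ge\theta\lambda_r(u)$ and there is an open circuit around $A(x_i;2u,3u)$.
- Open paths in disjoint corridors join each $B(x_i,2u)$ to $B(x_{i+1},2u)$, and join $B(x_1,2u)$ and $B(x_m,2u)$ to $\partial B(0,3t)$. Each corridor avoids the other discs $B(x_j,3u)$, and those between consecutive discs lie in $B(0,t)$.

The path realizing $Y_r(x_i,u)$ extends to an ear of the $i$-th circuit. The circuit and the ear form a 2-connected graph, which the two adjacent connecting paths first hit at distinct sites. Join these sites by disjoint paths to a circuit containing the long path. This cuts the long path into at most three parts. By (4.1), one of the two ways around has $\ell_r\ge(\theta\lambda_r(u)-2)/3$.

Concatenating gives $Y_r(0,t)\ge ck^2\lambda_r(u)\ge ck^c\lambda_r(t)$, by (6.3). It remains to choose $k_0$ large. ∎

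## 7 True and coarse lengths are asymptotically proportional

**Proposition 7.1 (Proportionality).** Let $r_i\ge1/2$ and $R_i/r_i\to\infty$. Along a subsequence, there is $a\in(0,\infty)$ such that, for all $0<u<u'$ and $\varepsilon>0$, with probability tending to one,
$$\frac{L_{r_i}(u'R_i)}{\lambda_{r_i}(R_i)}\ge a\frac{L(uR_i)}{\lambda(R_i)}-\varepsilon\qquad\text{and}\qquad a\frac{L(u'R_i)}{\lambda(R_i)}\ge\frac{L_{r_i}(uR_i)}{\lambda_{r_i}(R_i)}-\varepsilon.$$

*Proof.* We drop the index $i$ and set $F=\ell_{1/2}/\lambda(R)$ and $G=\ell_r/\lambda_r(R)$.

*Step 1: The optimal constants.* Say that $a'\ge0$ is **admissible** if the following holds for all $N,M,\varepsilon>0$. With probability tending to one, every system $\gamma$ of at most $N$ paths in $\Lambda_{MR}$ has a modification $\tilde\gamma$ within distance $\varepsilon R$ such that
$$G(\tilde\gamma)\ge a'F(\gamma)-\varepsilon.$$
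Let $a$ be the supremum of the admissible constants. Define $b$ in the same way, with $F$ and $G$ exchanged.

By Lemma 4.1, the maxima of $F$ and $G$ over such systems are tight. So both suprema are themselves admissible. The same lemma gives $a,b\le C$.

Passing to a subsequence can only increase $a$ and $b$. Take nested subsequences, the $m$-th bringing $a+b$ within $1/m$ of its supremum over all subsequences of the previous one. On the diagonal subsequence, no further extraction increases $a$ or $b$.

It suffices to prove that $ab\ge1$ on this subsequence. Suppose that $ab<1$.

*Step 2: Pockets that improve one of the constants.* Let $\kappa=(1-ab)/(1+b)>0$. Any numbers $V,V'\ge0$ satisfy
$$V'-aV\ge\kappa V\qquad\text{or}\qquad V-bV'\ge\kappa V.\tag{7.1}$$

Let $K_*=K_*(\eta_*)$, and write $w(t)=\lambda(t)/\lambda(R)$. By (6.3), $w(t)$ is comparable to $\lambda_r(t)/\lambda_r(R)$. So there is an absolute $C_3$ such that, when $s_j=K_*t_j$, the subpath removed in Proposition 5.3 has length at most $C_3w(t_j)$. This holds for whichever of $F$ and $G$ the proposition is applied to.

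Choose $T$ with $\kappa T\ge(a+b)C_3+1$. Take $q$ from Lemma 6.3 and $J=J(\eta_*,q)$.

Let $s=\delta R$, where $1/\delta$ is an integer. Consider the $2J$ scales $t_j=K_*^{j-2J-2}s$, for $1\le j\le2J$. Let $H_j=\{Y_{1/2}(0,t_j)\ge T\lambda(t_j)\}$. Let $V$ and $V'$ be the values of the pocket at $(0,t_j)$, measured with $F$ and with $G$.

By Lemma 5.1, one of the two alternatives in (7.1), intersected with $H_j\cap\{V\ge Tw(t_j)\}$, is a $q$-pattern. The same alternative works for at least $J$ of the $2J$ scales. After a further diagonal extraction, this alternative is eventually constant in $i$ for each $\delta$. One alternative then occurs for arbitrarily small $\delta$. We treat the first. The second is handled in the same way, exchanging $(F,a,V)$ with $(G,b,V')$.

We now have $J$ patterns whose pockets satisfy
$$V'-aV-aC_3w(t_j)\ge w(t_j)\ge c_Jw(s),\tag{7.2}$$
where $c_J>0$ does not depend on $\delta$.

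*Step 3: The improvement.* Let $\gamma$ be a system of at most $N$ paths in $\Lambda_{MR}$. Apply Corollary 5.4 for the length $F$. Then delete the part of the new system strictly between the terminals of each of the pockets obtained. The resulting system $\gamma_1$ has at most $N+C(M/\delta)^2$ paths, a bound independent of $i$. By (4.1),
$$F(\gamma_1)\ge F(\gamma)-\sum_{\text{pockets}}\big(V+C_3w(t_j)\big)-o(1).$$

Since $a$ is admissible, $\gamma_1$ has a modification $\gamma_2$ within distance $\varepsilon R/2$ with $G(\gamma_2)\ge aF(\gamma_1)-\varepsilon/4$. The two terminals of each pocket are endpoints of different paths of $\gamma_2$. A path entering the pocket would need both terminals, so $\gamma_2$ enters no pocket.

We can therefore fill each pocket with a $G$-optimal path. For small $\delta$, this gives a modification $\tilde\gamma$ of $\gamma$ within distance $\varepsilon R$. By (7.2),
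$$G(\tilde\gamma)\ge aF(\gamma)+c_Jw(s)\big(c\,n_s(\gamma)-N\Xi\big)-\varepsilon/2.$$
By Lemma 4.2, $w(s)n_s(\gamma)\ge cF(\gamma)-Nw(s)\Xi$. By (6.3), $\mathbb E[w(s)\Xi]\le C\delta\log(2M/\delta)$, which tends to $0$ with $\delta$. Hence $a+c\,c_J$ is admissible along our last subsequence. This contradicts Step 1. ∎

## 8 Coarse lengths are determined by quad crossings

### 8.1 Separating the strands of a path

**Proposition 8.1 (Separation).** Fix $M,\varepsilon,\eta>0$. There is $\delta>0$ such that, for large $R$, the following holds with probability at least $1-\eta$. For every open path $\gamma$ in $\Lambda_{MR}$ there is an open path $\tilde\gamma$ such that, for suitable parametrizations by $[0,1]$:

1. $|\gamma(t)-\tilde\gamma(t)|\le\varepsilon R$ for all $t$;
2. if $|\tilde\gamma(t)-\tilde\gamma(t')|\le\delta R$, then $\tilde\gamma[t,t']$ has diameter at most $\varepsilon R$.

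Step 2 below is a thickened form of the cut criterion for disjoint paths in a disc [RS].

*Proof.* We may take $\varepsilon$ small, and prove the statement with $C\varepsilon$ and $\delta/2$ in place of $\varepsilon$ and $\delta$.

By Lemma 3.2, with high probability each point $x$ of $\varepsilon R\mathbb Z^2\cap\Lambda_{(M+1)R}$ has a wall $W_x$ in $A(x;\varepsilon R,2\varepsilon R)$. Each wall has at most $K$ open sites, at mutual distances greater than $\delta_1R$, where $\delta_1\le\varepsilon$. We also assume the conclusion of Lemma 3.1 in $\Lambda_{(M+2)R}$, with $2K$ discs and $\rho=\delta_1/4$. This fixes $\delta$. The rest of the proof is deterministic.

Let $D_x$ be the triangulated disc bounded by $W_x$. In Steps 1 and 2 we fix $x$, write $W=W_x$ and $D=D_x$, and assume that both ends of $\gamma$ lie outside $B(x,3\varepsilon R)$.

*Step 1: The cut condition.* A **strand** is a maximal subpath of $\gamma$ in $D$ with at least one edge. There are at most $K$ strands. They are disjoint, and each joins two open sites of $W$. From now on we treat as closed the sites where $\gamma$ only touches $W$ from outside.

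For sites $v,v'\in D$, let $\operatorname{gap}(v,v')$ be the least $j$ such that some path in $D$ from $v$ to $v'$ has its open sites covered by $j$ discs of radius $\delta R$. For closed sites $w,w'\in W$, let $n(w,w')$ be the number of strands whose ends separate $w$ from $w'$ on $W$. We claim that
$$\operatorname{gap}(w,w')\ge n(w,w').\tag{8.1}$$

Suppose not, and take a path realizing the gap. It meets every separating strand, so two strands meet it in the same disc. Let $y$ be one of these meeting sites. Between its two visits to $B(y,2\delta R)$, the path $\gamma$ passes two distinct open sites of $W$, so it leaves $B(y,\delta_1R/3)$. This gives four disjoint open arms around $y$.

The site $y$ lies on $W$, or on an ear of $W$ contained in the chosen path. By 2-connectivity, there are two disjoint arms from $y$ whose truly open sites are covered by $2K$ discs. This contradicts Lemma 3.1, and proves (8.1).

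*Step 2: Rerouting inside one wall.* Fix a closed site $w_0\in W$. For a strand $e$, let $I_e$ be the arc of $W$ strictly between its ends that avoids $w_0$. These arcs are nested or disjoint. For closed $w\in I_e$, let $n_e(w)$ count the strands $f\ne e$ with $w\in I_f\subset I_e$. Set
$$\Phi_e=\{v\in D:\ \operatorname{gap}(w,v)\le n_e(w)\text{ for some closed }w\in I_e\}.$$

The set $\Phi_e$ contains the closed sites of $I_e$, and every closed neighbor in $D$ of its own sites. For closed $w\in I_e$ and closed $w'\in W\setminus I_e$ we have $n(w,w')\ge n_e(w)+1$, so $w'\notin\Phi_e$ by (8.1). Each open site of $W\setminus I_e$ has a closed neighbor in $W\setminus I_e$. Hence $\Phi_e$ avoids $W\setminus I_e$.

Let $P_e$ be the set of sites of $D\setminus\Phi_e$ adjacent to $\Phi_e$. They are all open, and they include both ends of $e$. Since $I_e\subset\Phi_e\cup P_e$, every path in $D$ from $I_e$ to the opposite arc meets $P_e$. By duality in a triangulated disc, $P_e$ contains a path $\tilde e$ joining the ends of $e$.

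We claim that for $e\ne f$, no path in $D$ of diameter at most $\delta R-2$ joins $\tilde e$ to $\tilde f$.

- If $I_f\subset I_e$, then $n_e\ge n_f+1$ on $I_f$. Such a path would lie in $\Phi_e$, which $\tilde e$ avoids.
- If $I_e$ and $I_f$ are disjoint, such a path would give closed sites $w\in I_e$ and $w'\in I_f$ with $\operatorname{gap}(w,w')\le n_e(w)+n_f(w')+1<n(w,w')$. This contradicts (8.1).

Replacing each $e$ by $\tilde e$ therefore gives a self-avoiding open path. It has the following property.

$(\ast)$ If two of its points are within distance $\delta R/2$ and one of them lies in $D$, then the subpath between them stays in $B(x,3\varepsilon R)$.

Indeed, if the point in $D$ is farther than $\delta R$ from $W$, the claim shows that both points lie on the same new strand. Otherwise both are within $2\delta R$ of a site of $W$. A failure of $(\ast)$ would then give four open arms, and two arms along $W$, contradicting Lemma 3.1.

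*Step 3: Treating all walls.* Split the centers $x$ into their $100$ classes modulo $10\varepsilon R\mathbb Z^2$, and treat them class by class. To treat $x$, first erase any initial or final segment of the current path that lies in $B(x,3\varepsilon R)$, and shrink the time interval accordingly. Then apply Step 2, giving each new strand the time interval of the old one.

Within one class, each point moves by at most $4\varepsilon R$ and each end is trimmed at most once. So points move by at most $400\varepsilon R$ in total, and the erased ends of $\gamma$ have diameter at most $C\varepsilon R$. If everything is erased, a single site will do for $\tilde\gamma$.

Call two times **related** if the original path has diameter at most $1000\varepsilon R$ between them. After each step, two times are related whenever their current positions are within $\delta R/2$ and one of these lies in a disc $D_x$ already treated. For the disc just treated, this follows from $(\ast)$. If neither position is in that disc, neither has moved, and induction applies.

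The discs $D_x$ cover the final path. Extending it by constants on the erased time intervals gives $\tilde\gamma$. ∎

### 8.2 Transfer between two configurations

**Proposition 8.2 (Transfer).** Fix $k\ge1$, $0<u<u'$ and $\eta>0$. There is a finite family of quads such that, for large $R$ and $R'$, the configuration $\omega$ has the following property with probability at least $1-\eta$. Every configuration $\omega'$ for which $\chi_{R'}(\omega')$ agrees with $\chi_R(\omega)$ on this family satisfies
$$L_{R'/k}(u'R';\omega')\ge L_{R/k}(uR;\omega)-1.$$

*Proof.* We measure distances in units of $R$ for $\omega$, and of $R'$ for $\omega'$. Let $\gamma$ realize $L_{R/k}(uR;\omega)$. By (P1), with high probability the sum defining its length has at most $N_0$ nonzero terms, for a fixed $N_0$. Choose $\varepsilon$ with $6\varepsilon kN_0<1$ and $3\varepsilon<u'-u$.

Proposition 8.1 turns $\gamma$ into a path $\gamma_1$, with parameters $\varepsilon$ and $\delta\le\varepsilon$. A second application turns $\gamma_1$ into $\gamma_2$, with parameters $\varepsilon'=\delta/1000$ and $\delta'\le\varepsilon'$.

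*Step 1: Curves near $\gamma_1$ follow $\gamma$.* Consider a curve that stays within $\delta/3$ of $\gamma_1$, and whose ends are within $\delta/3$ of the respective ends of $\gamma_1$. Sample it at consecutive points at most $\delta/3$ apart. Attach to them times $\tau_0=0,\tau_1,\dots,\tau_p=1$ at which $\gamma_1$ is within $\delta/3$.

By separation, $\gamma_1$ has diameter at most $\varepsilon$ between $\tau_{i-1}$ and $\tau_i$. So for every $t$, the first sample point with $\tau_i\ge t$ is within $3\varepsilon$ of $\gamma(t)$. Its index is nondecreasing in $t$.

Since $\phi$ is $1$-Lipschitz, an open path of $\omega'$ of this kind has coarse length at least $L_{R/k}(uR;\omega)-6\varepsilon kN_0$. It also lies in $\Lambda_{u'R'}$. It remains to find such a path.

*Step 2: A quad around $\gamma_2$.* Fix a square grid of rational mesh at most $\delta'/10$. Let $S,S'$ be unions of grid squares that form squares of side about $\delta/20$ around the two ends of $\gamma_2$. If $S$ meets $S'$, then $\gamma$ has diameter at most $3\varepsilon$ and coarse length $0$, and there is nothing to prove.

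Otherwise, let $\pi$ be a subarc of $\gamma_2$ that joins $S$ to $S'$ and meets them only at its ends. Let $U$ be the union of the closed grid squares outside $S\cup S'$ that meet $\pi$. Its interior is connected.

Every bounded component of the complement of $U$ has diameter at most $3\varepsilon'$. To see this, take a closed curve in $U$ winding around the component. Cut it into arcs of diameter at most $\delta'/10$, and join each cut point to $\pi$ within its grid square. Closing up each arc along $\pi$ gives a loop in $U$, of diameter at most $3\varepsilon'$ by separation. Since $\pi$ is an arc, the winding numbers of these loops add up to that of the original curve. So one of the loops winds around the component.

Filling in these components therefore gives a polygonal Jordan domain that avoids the interiors of $S$ and $S'$ and lies within $\delta/10$ of $\gamma_1$. Mark the grid edges of $\partial S$ and $\partial S'$ that contain the ends of $\pi$. This quad belongs to a finite deterministic family, and $\pi$ crosses it. Hence it is crossed in $\omega'$, and the crossing gives a path as in Step 1. ∎

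## 9 The scaling limit result

*Proof of Theorem 1.1.*

*Step 1: Comparing two sequences of scales.* Let $R_i,R_i'\to\infty$. Let $\omega_i,\omega_i'$ be coupled so that, for each quad, $\chi_{R_i}(\omega_i)$ and $\chi_{R_i'}(\omega_i')$ agree with probability tending to one. Such a coupling exists because $\chi_R$ converges in distribution. Set
$$Z_i(u)=\frac{L(uR_i;\omega_i)}{\lambda(R_i)},\qquad Z_i'(u)=\frac{L(uR_i';\omega_i')}{\lambda(R_i')}.$$

Let $k_i\to\infty$ slowly, so that $R_i/k_i$ and $R_i'/k_i$ tend to infinity. If the growth is slow enough, the conclusion of Proposition 8.2 with $k=k_i$ holds in both directions with probability tending to one, for each pair of rationals $u<u'$.

The means $\lambda_{R_i/k_i}(R_i)$ and $\lambda_{R_i'/k_i}(R_i')$ tend to infinity by (6.3). By the transfer and Lemma 4.1, their ratio is bounded away from $0$ and $\infty$. Extract a subsequence on which it converges, and apply Proposition 7.1 to both sequences.

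Along a subsequence, we obtain $\kappa\in(0,\infty)$ such that, for all $u<u'$ and $\varepsilon>0$, with probability tending to one,
$$Z_i'(u')\ge\kappa Z_i(u)-\varepsilon\qquad\text{and}\qquad\kappa Z_i(u')\ge Z_i'(u)-\varepsilon.\tag{9.1}$$
All these variables are uniformly integrable, by Lemma 4.1.

*Step 2: Regular variation.* By doubling and Helly's theorem, every sequence $R_i\to\infty$ has a subsequence along which $\lambda(uR_i)/\lambda(R_i)$ converges for all $u>0$. The limit $f$ is positive and nondecreasing, and $f(1)=1$.

Fix $v>0$ and take $R_i'=vR_i$. Taking expectations in (9.1) gives, for all $u<u'$,
$$\frac{f(vu')}{f(v)}\ge\kappa f(u)\qquad\text{and}\qquad\kappa f(u')\ge\frac{f(vu)}{f(v)}.$$
So if $f$ is continuous at $u$, it is continuous at $vu$. Since $v$ is arbitrary, $f$ is continuous everywhere. Then $f(vu)=\kappa f(u)f(v)$, and $u=1$ gives $\kappa=1$. Hence $f(u)=u^d$ for some $d$.

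If two sequences have limits $u^d$ and $u^{d'}$, then (9.1) gives $u^{d'}=\kappa u^d$ for all $u$. So $d=d'$, and the constant in (9.1) is always $\kappa=1$. Call the common exponent $d_{\max}$. We have shown that $\lambda(uR)/\lambda(R)\to u^{d_{\max}}$ for every $u>0$, which is item 1.

*Step 3: Convergence.* For $u'>1$, the nonnegative variable $Z_i(u')-Z_i(1)$ has mean tending to $(u')^{d_{\max}}-1$, and the same holds for $Z_i'$. Let $u'\downarrow1$ in (9.1). Since the argument applies within any subsequence,
$$Z_i(1)-Z_i'(1)\xrightarrow{\ \mathbb P\ }0.\tag{9.2}$$

By Skorokhod's theorem, choose configurations $\omega_n$ such that $\chi_n(\omega_n)\to\chi$ almost surely. By (9.2), $L(n;\omega_n)/\lambda(n)$ is Cauchy in probability. Call its limit $X$. Lemma 4.1 gives convergence of all moments, so $\mathbb E[X]=1$.

Now take two copies of the sequence $(\omega_n)$ that are conditionally independent given $\chi$. By (9.2), their limits agree almost surely. Hence $X$ is a measurable function of $\chi$.

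*Step 4: Properties of $X$.* The box $\Lambda_n$ contains two disjoint translates of $\Lambda_{n/3}$. So $X$ stochastically dominates $3^{-d_{\max}}\max(X',X'')$, where $X',X''$ are independent copies of $X$. This gives $\mathbb P(X=0)\le\mathbb P(X=0)^2$. As $\mathbb E[X]=1$, we get $X>0$ almost surely. Finally, Lemma 6.3 gives $\mathbb P(X\ge T)>0$ for every $T$. ∎

*Proof of Corollary 1.2.* The crossing probability is bounded below and $L^\times(n)\le L(n)$, so only the lower tail needs proof.

Fix $\eta>0$. By RSW there is $\delta>0$ such that, with probability at least $1-\eta$, every crossing meets $\Lambda_{(1-\delta)n}$. Cover this box by $O(\delta^{-2})$ discs of radius $R=\delta n/10$, centered at its sites. Apply Proposition 5.3 in each disc, with total failure probability at most $\eta$. For every $j$ use the pattern from Step 2 of Lemma 6.1, with $r=1/2$, at a good scale $t\ge c(\eta)n$.

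On these events, any crossing can be rerouted within $\Lambda_n$ through a pocket of value at least $\theta\lambda(t)$. By doubling, this is at least $c'(\eta)\lambda(n)$. ∎

**Remark 9.1 (The bounds on $d_{\max}$).** The lowest crossing has expected length $n^{4/3+o(1)}$ [MZ], so $d_{\max}\ge4/3$. Every site of a path counted by $Y_{1/2}(0,t)$ has two disjoint open arms to distance $t$. This has probability $t^{-\xi+o(1)}$, where $\xi=0.3566\ldots$ [NQSZ]. At good scales, $\theta^2\lambda(t)\le\mathbb E[Y_{1/2}(0,t)]\le t^{2-\xi+o(1)}$. Hence $d_{\max}\le2-\xi$.

## References

- [ABBDS] A. Adhikari, J. Borga, T. Budzinski, W. Da Silva, D. Sénizergues. The longest increasing subsequence of Brownian separable permutons. arXiv:2506.19123.
- [ADA] M. Aizenman, B. Duplantier, A. Aharony. Path crossing exponents and the external perimeter in 2D percolation. *Phys. Rev. Lett.* 83 (1999).
- [AG] M. Aizenman, G. Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. *J. Stat. Phys.* 63 (1991).
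- [CGGK] J. T. Cox, A. Gandolfi, P. Griffin, H. Kesten. Greedy lattice animals I: upper bounds. *Ann. Appl. Probab.* 3 (1993).
- [CN] F. Camia, C. M. Newman. Two-dimensional critical percolation: the full scaling limit. *Comm. Math. Phys.* 268 (2006).
- [DHS] M. Damron, J. Hanson, P. Sosoe. On the chemical distance in critical percolation II. arXiv:1601.03464.
- [DMMY] I. Đanković, M. Markering, J. Miller, Y. Yuan. The scaling limit of random walk and the intrinsic metric on planar critical percolation. arXiv:2604.14122.
- [GM] E. Gwynne, J. Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. *Invent. Math.* 223 (2021).
- [GPS] C. Garban, G. Pete, O. Schramm. Pivotal, cluster and interface measures for critical planar percolation. *J. Amer. Math. Soc.* 26 (2013).
- [HA] J.-P. Hovi, A. Aharony. Renormalization group calculation of distribution functions: structural properties for percolation clusters. *Phys. Rev. E* 56 (1997).
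- [JS] H.-K. Janssen, O. Stenull. Linear polymers in disordered media: the shortest, the longest and the mean(est) SAW on percolation clusters. arXiv:1111.5363.
- [K] H. Kesten. On the number of self-avoiding walks. *J. Math. Phys.* 4 (1963).
- [MZ] G. J. Morrow, Y. Zhang. The sizes of the pioneering, lowest crossing and pivotal sites in critical percolation on the triangular lattice. *Ann. Appl. Probab.* 15 (2005).
- [N] P. Nolin. Near-critical percolation in two dimensions. *Electron. J. Probab.* 13 (2008).
- [NQSZ] P. Nolin, W. Qian, X. Sun, Z. Zhuang. Backbone exponent for two-dimensional percolation. arXiv:2309.05050.
- [RS] N. Robertson, P. D. Seymour. Graph minors VI: disjoint paths across a disc. *J. Combin. Theory Ser. B* 41 (1986).
- [S] S. Smirnov. Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits. *C. R. Acad. Sci. Paris* 333 (2001).
- [SA] D. Stauffer, A. Aharony. *Introduction to Percolation Theory*. Taylor and Francis, 1992.
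- [SS] O. Schramm, S. Smirnov. On the scaling limits of planar percolation. *Ann. Probab.* 39 (2011).
- [SW] S. Smirnov, W. Werner. Critical exponents for two-dimensional percolation. *Math. Res. Lett.* 8 (2001).
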